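\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cf}{{\rm cf}}
\newcommand{\otp}{{\rm otp}}
\newcommand{\tp}{{\rm tp}}
\newcommand{\Ord}{{\rm Ord}}
\newcommand{\Levy}{{\rm Levy}}
\newcommand{\Lt}{{\rm Left}}
\newcommand{\Proof}{\noindent{\sc Proof}\hskip0.2in}
\newcommand{\qed}{\hfill\rule{6pt}{6pt}\medskip}

\title{Long homogeneous sets at successors of singular cardinals of any cofinality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If $\mu$ is a singular limit of strongly compact cardinals, of any cofinality,
then $\mu^+\to(\alpha)^2_k$ for all $\alpha<\mu^+$ and all finite $k$.
Relative to supercompact cardinals, it is consistent with GCH that this holds
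for $\mu=\aleph_{\omega_1}$, and even for every singular $\mu$ at once.
\end{abstract}

\section{Introduction}

We prove that the Baumgartner--Hajnal theorem can hold at the successor of a
singular cardinal of uncountable cofinality. The notation is the usual one.

\begin{definition}
For ordinals $\lambda,\alpha$ and a cardinal $\theta$, the relation
$\lambda\to(\alpha)^2_\theta$ says that every $c:[\lambda]^2\to\theta$ is
constant on the pairs from some set of order type $\alpha$. We write $c(x,y)$
for $c(\{x,y\})$ when $x<y$.
\end{definition}

The problem, which goes back to Erd\H os and Hajnal, is the following.
\begin{description}
\item[$(*)$] For which infinite cardinals $\mu$ can
$\mu^+\to(\alpha)^2_k$ hold for all $\alpha<\mu^+$ and all $k<\omega$?
\end{description}
For strong limit $\mu$, the Erd\H os--Rado theorem \cite{ER} gives
$\alpha=\mu+1$. Baumgartner and Hajnal \cite{BH} proved the full relation for
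$\mu=\aleph_0$. For regular uncountable $\mu=2^{<\mu}$, Baumgartner, Hajnal and
Todor\v cevi\'c \cite{BHT} reach $\mu+\zeta$ when $2^{|\zeta|}<\mu$. Shelah
\cite{Sh761} obtains goals of the form $\mu+\zeta$ with infinitely many colours
above a strongly compact cardinal. For measurable $\mu$, Foreman and Hajnal
\cite{FH} reach every $\alpha$ below a certain ordinal $\Omega(\mu)<\mu^+$.

When $\mu$ is singular of uncountable cofinality, even homogeneous rectangles
are hard to find. Erd\H os, Hajnal and Rado \cite[Problem 11]{EHR} asked for
one of size $\mu\times\mu$ inside $\mu^+\times\mu$, for
$\mu=\aleph_{\omega_1}$. Our starting point is Shelah's paper \cite{Sh586} on
that question. He finds a rectangle of type $(\mu+1)\times\mu$ when $\mu$ is
strong limit singular and $2^\mu>\mu^+$, and one of type $\alpha\times\mu$, for
any $\alpha<\mu^+$, when $\mu$ is a singular limit of measurable cardinals.
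Garti and Villaveces \cite{GV} treat type $\alpha\times\mu$ under the first
hypothesis. One side of each of these rectangles has order type $\mu$.
For $(*)$ both sides must be arbitrarily long, and the pairs inside each side
must be controlled as well.

We prove the full relation for every strong limit singular $\mu$ with the
property $\otimes_\mu$ below (Theorem \ref{main}). We then show that, with GCH,
every singular cardinal may have this property (Theorem \ref{con}).

A {\em $V$-ultrafilter} on $I\in V$ is an ultrafilter of the algebra
${\cal P}(I)^V$, possibly lying in a generic extension. We call it
{\em $\lambda$-complete} if it is closed under intersections of sequences of
length $<\lambda$ which belong to $V$. On $I=[\nu]^{<\lambda}$ it is {\em fine}
if it contains $\{\sigma:\xi\in\sigma\}$ for each $\xi<\nu$.

\begin{definition}\label{good}
Let $\mu$ be strong limit singular and let $\aleph_0\le\delta<\mu$.
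\begin{enumerate}
\item A regular cardinal $\lambda\in(\delta,\mu)$ is {\em $\delta$-good} if for
every cardinal $\nu\in[\lambda,\mu)$ some $\delta^+$-closed forcing notion of
cardinality $<\mu$ adds a fine $\lambda$-complete $V$-ultrafilter on
$[\nu]^{<\lambda}$.
\item $\otimes_\mu$ says that for every infinite $\delta<\mu$ there is a
$\delta$-good cardinal.
\end{enumerate}
\end{definition}
Every singular limit of strongly compact cardinals has this property, with
trivial forcing notions. For that case all generic extensions in the proof of
Theorem \ref{main} may be read as $V$.

We shall embed a well founded tree into $\mu^+$ so that each node has the same
colours as its parent towards many nodes on its left. There are $\mu$ such
nodes, while a counting argument gives agreement on fewer than $\mu$ objects.
So we replace each subtree by a small set of iterated ultrafilter limits.
Agreement on these limits will imply agreement on a part of the subtree of
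large order type. The loss of order type is measured by the rank of Galvin and
Hajnal \cite{GH}. The tree is designed so that each of its nodes is expanded
just once, at one of $\cf(\mu)$ stages fixed in advance. Thus nothing has to be
intersected at limit stages, which is what allows uncountable cofinality.

Several ingredients are known. Limit colours along ultrafilters are used in
\cite{BH}, \cite{FH} and \cite{Sh586}. Claim \ref{gauge}(3) is a relative of
the theorem of Komj\'ath and Shelah \cite{KS} on order types carrying few
colours. Claim \ref{wf} adapts Kunen's argument \cite{Ku} that an ordinal is
moved by only finitely many measurable cardinals. Claim \ref{embed} is a
ramification argument as in \cite{ER}, and the forcing in Theorem \ref{con}
is a longer version of Magidor's \cite{Ma}.

We leave the following open.
\begin{question}
\begin{enumerate}
\item What is the consistency strength of the relation in $(*)$ for
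$\mu=\aleph_{\omega_1}$?
\item Assume $\otimes_\mu$ and $\aleph_0\le\theta<\cf(\mu)$. For which $\alpha$
does $\mu^+\to(\alpha)^2_\theta$ hold?
\end{enumerate}
\end{question}

Let us fix the notation for ranks. If $D$ is an $\aleph_1$-complete proper
filter on $I$, then $<_D$ is well founded on the functions $f:I\to\Ord$, and we
put
\[\|f\|_D=\sup\{\|g\|_D+1:g<_Df\}.\]
This rank is monotone with respect to $\le_D$, and every ordinal below
$\|f\|_D$ is the rank of some $g<_Df$. We identify an ordinal $a$ with the
constant function, so $a\le\|a\|_D=\{\|f\|_D:f\in{}^Ia\}$. For regular
uncountable $\rho\le\nu$, let $D(\rho,\nu)$ be the filter on $[\nu]^{<\rho}$
generated by the sets $\{\sigma:\sigma_0\subseteq\sigma\}$, where
$\sigma_0\in[\nu]^{<\rho}$. It is $\rho$-complete, and every fine
$\rho$-complete $V$-ultrafilter on $[\nu]^{<\rho}$ extends it.

\begin{remark}
{\em The numbers of colours in Theorem \ref{main} cannot be improved. By
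Milner and Rado \cite{MR}, each $y<\mu^+$ is a union of sets $a^y_n$
($n<\omega$) with $\otp(a^y_n)\le\mu^n$. Colouring $x<y$ by the first $n$ with
$x\in a^y_n$ shows that $\mu^+\not\to(\mu^\omega+1)^2_{\aleph_0}$ (ordinal
powers). Also, fix cardinals $\mu_i<\mu$ ($i<\cf(\mu)$) increasing to $\mu$,
and cover each $y<\mu^+$ by sets $a^y_i$ of cardinality $\le\mu_i$. The
corresponding colouring takes $\cf(\mu)$ values on every set of cardinality
$\mu$.}
\end{remark}

\section{Main result}

Given a colouring $c$ of pairs, call a set $X$ of ordinals {\em simple} if for
every $z\in X$ there are only finitely many functions of the form
$c(\cdot,y)\restriction(X\cap z)$ with $y\in X\setminus z$. Subsets of simple
sets are simple.

\begin{theorem}\label{main}
Let $\mu$ be a strong limit singular cardinal satisfying $\otimes_\mu$, and let
$\alpha<\mu^+$ and $\theta<\mu$. Then:
\begin{enumerate}
\item $\mu^+\to(\alpha)^2_k$ for every $k<\omega$;
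\item every $c:[\mu^+]^2\to\theta$ has a simple set of order type $\alpha$ on
whose pairs it takes at most $\cf(\mu)$ values;
\item there is $\beta<\mu^+$ such that for every $d:\mu^+\times\beta\to\theta$
there are $A\subseteq\mu^+$ and $B\subseteq\beta$, both of order type $\alpha$,
with $d(y,x)=d(y',x)$ for all $y,y'\in A$ and $x\in B$.
\end{enumerate}
\end{theorem}

\Proof Put $\kappa=\cf(\mu)$. Part 1) is a consequence of part 2) and the next
claim.

\begin{claim}\label{ramsey}
For $\alpha_0,\dots,\alpha_{k-1}<\mu^+$ there is $\gamma<\mu^+$ with the
following property. If $\otp(X)=\gamma$ and $X$ is simple for $c:[X]^2\to k$,
then for some $l<k$ there is a subset of $X$ of type $\alpha_l$ which is
homogeneous in colour $l$.
\end{claim}

\Proof We use induction on the natural sum of the $\alpha_l$. If some
$\alpha_l\le1$, take $\gamma=1$. Otherwise write
$\alpha_l=\sum_{\xi<\chi_l}\alpha_{l,\xi}$, where $\chi_l<\mu$ is a cardinal
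and $\alpha_{l,\xi}<\alpha_l$. For each $l,\xi$ apply the induction hypothesis
with $\alpha_l$ replaced by $\alpha_{l,\xi}$. Let $\gamma'<\mu^+$ be an ordinal
power of $\omega$ above all the resulting ordinals. Put
$\chi=(2^{\chi_0+\dots+\chi_{k-1}+\aleph_0})^+$ and $\gamma=\gamma'\cdot\chi$.

Split $X$ into consecutive blocks $X_\zeta$ ($\zeta<\chi$) of type $\gamma'$.
By simplicity, the points of $X_\zeta$ have finitely many patterns of colours
towards the earlier blocks. They also have finitely many patterns towards the
later blocks, since such a pattern is determined by its values at finitely many
points and $k$ is finite. As $\gamma'$ is a power of $\omega$, both patterns
are constant on some $X'_\zeta\subseteq X_\zeta$ of type $\gamma'$. Then $c$ is
constant on $X'_\zeta\times X'_{\zeta'}$ whenever $\zeta<\zeta'$.

By the Erd\H os--Rado theorem, there are $l<k$ and an increasing sequence
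$\langle\zeta_\xi:\xi<\chi_l\rangle$ on which all these constants equal $l$.
If some $X'_{\zeta_\xi}$ has a subset of type $\alpha_m$ homogeneous in a
colour $m\ne l$, we are done. Otherwise each $X'_{\zeta_\xi}$ has a subset of
type $\alpha_{l,\xi}$ homogeneous in colour $l$, and we take the union of these
subsets. \qed

The proof of 2) and 3) is divided into six stages.

\medskip\noindent{\bf Stage A: Ranks.}

\begin{claim}\label{bound}
If $\kappa<\rho=\cf(\rho)\le\nu<\mu$ and $a<\mu^+$, then
$\|a\|_{D(\rho,\nu)}<\mu^+$.
\end{claim}

\Proof Let $D=D(\rho,\nu)$ and $I=[\nu]^{<\rho}$. Partition $a$ into sets $a_j$
($j<\kappa$) of cardinality $<\mu$. For $f:I\to a$ let $A_j=f^{-1}[a_j]$. Then
\[\|f\|_D=\min\{\|f\restriction A_j\|_{D\restriction A_j}:
A_j\mbox{ is $D$-positive}\}.\]
The inequality $\le$ holds because restriction preserves $<_D$. For $\ge$, show
by induction on $b$ that if all ranks on the right are $\ge b$, then
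$\|f\|_D\ge b$. This holds for any $f:I\to\Ord$ and any partition of $I$ into
$\kappa$ sets: given $b'<b$, choose on each positive piece a smaller function
of rank $b'$, and glue these functions, using $\kappa^+$-completeness.

There are at most $\mu$ functions from a subset of $I$ into one of the $a_j$.
Hence $\|a\|_D=\{\|f\|_D:f\in{}^Ia\}$ has cardinality $\le\mu$. \qed

\begin{claim}\label{wf}
For $n<\omega$ let $\rho_n$ be $\aleph_0$-good, $\rho_n\le\nu_n<\mu$,
$I_n=[\nu_n]^{<\rho_n}$ and $D_n=D(\rho_n,\nu_n)$. Assume
$2^{|I_n|}<\rho_{n+1}$ for all $n$. Then there are no ordinals $a_n$ such that
$a_{n+1}<\|a_n\|_{D_n}$ for all $n$.
\end{claim}

\Proof Let $I^n=I_0\times\dots\times I_{n-1}$, so $I^0=\{\emptyset\}$. For a
subset $B$ of $I^{n+1}$ and a function $F$ on $I^{n+1}$, let $B^\sigma$ and
$F^\sigma$ be the sections obtained by fixing the last coordinate to be
$\sigma$. Call $B\subseteq I^0$ {\em large} if it is nonempty, and call
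$B\subseteq I^{n+1}$ {\em large} if $B^\sigma$ is large for $D_n$-almost all
$\sigma$. For ordinal valued functions put
\[N_0(F)=F(\emptyset),\qquad
N_{n+1}(F)=\|\sigma\mapsto N_n(F^\sigma)\|_{D_n}.\]
We first note:
\begin{description}
\item[$(*)_1$] if $b<N_n(F)$, then there is $F'$ with $N_n(F')\ge b$ and
$F'<F$ on a large set.
\end{description}
This is clear for $n=0$. For $n+1$, choose $g$ of $D_n$-rank $b$ with
$g(\sigma)<N_n(F^\sigma)$ almost everywhere, and apply the induction hypothesis
to each of these sections.

Suppose that the $a_n$ exist. We choose $F_n:I^n\to\Ord$ with
$N_n(F_n)\ge a_n$, starting with $F_0(\emptyset)=a_0$. Viewed as a function on
$I^{n+1}$, the function $F_n$ has $N_{n+1}$-value at least
$\|a_n\|_{D_n}>a_{n+1}$. So $(*)_1$ gives $F_{n+1}$ and a large
$B_{n+1}\subseteq I^{n+1}$ such that $F_{n+1}(s)<F_n(s\restriction n)$ for
$s\in B_{n+1}$.

Force with the full product of $\aleph_1$-closed notions adding
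$\rho_n$-complete $V$-ultrafilters $U_n\supseteq D_n$. Every large
$B\subseteq I^n$ from $V$ contains a product of members of
$U_0,\dots,U_{n-1}$. This follows by induction on $n$: for large
$B\subseteq I^{n+1}$, the map $\sigma\mapsto B^\sigma$ has at most
$2^{|I^n|}<\rho_n$ values, so on a set in $U_n$ it is constant with a large
value.

Choose such a product inside each $B_{n+1}$. The sequence of these choices is
in $V$, as the forcing is $\aleph_1$-closed. So for each $m$ there is
$\sigma_m$ belonging to all the $m$-th factors. Now the ordinals
$F_n(\sigma_0,\dots,\sigma_{n-1})$ strictly decrease, a contradiction. \qed

\noindent{\bf Stage B: Gauges.}

We need a substitute for order type which makes sense for sets of
ultrafilters.

\begin{definition}
A {\em $\delta$-gauge} on a set $P$ is a function $r:{\cal P}(P)\to\Ord$ with
the following property. Let $D$ be an $\aleph_1$-complete proper filter on a
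set $I$ with $|I|\le\delta$. Let $J$ and $J_\sigma$ ($\sigma\in I$) be subsets
of $P$ such that each member of $J$ lies in $J_\sigma$ for $D$-almost all
$\sigma$. Then
\[r(J)\le\|\sigma\mapsto r(J_\sigma)\|_D.\]
\end{definition}
Taking $|I|=1$ shows that a gauge is monotone. Order type is a $\delta$-gauge
on any set of ordinals, for every $\delta$. Indeed, the functions
$\sigma\mapsto\otp(J_\sigma\cap p)$, for $p\in J$, are $<_D$-increasing in $p$
and lie $<_D$-below $\sigma\mapsto\otp(J_\sigma)$.

\begin{claim}\label{gauge}
\begin{enumerate}
\item If the $r_w$ are $\delta$-gauges on disjoint sets $L_w$, then
$J\mapsto\sup_w r_w(J\cap L_w)$ is a $\delta$-gauge on their union.
\item Let $r$ be a $\delta$-gauge on $R$ and let $u\notin R$. Put
$r'(J)=r(J\cap R)+1$ if $u\in J$, and $r'(J)=0$ otherwise. Then $r'$ is a
$\delta$-gauge on $R\cup\{u\}$.
\item Let $r$ be a $\nu^{<\rho}$-gauge on $P$ with
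$r(P)\ge\|a\|_{D(\rho,\nu)}$. For any partition of $P$ into at most $\nu$
pieces, some union $J$ of fewer than $\rho$ pieces has $r(J)\ge a$.
\end{enumerate}
\end{claim}

\Proof 1) holds by monotonicity of the rank. In 2), if $u\in J$ then
$r'(J_\sigma)>r(J_\sigma\cap R)$ almost everywhere, so the rank strictly
increases. For 3), index the pieces by ordinals below $\nu$, and for
$\sigma\in[\nu]^{<\rho}$ let $J_\sigma$ be the union of the pieces with index
in $\sigma$. If $r(J_\sigma)<a$ for all $\sigma$, then
$r(P)\le\|\sigma\mapsto r(J_\sigma)\|_{D(\rho,\nu)}<\|a\|_{D(\rho,\nu)}$,
contrary to the assumption. \qed

The next claim replaces a set with a gauge by a small set of ultrafilters,
again with a gauge.

\begin{claim}\label{reduce}
Let $\rho,\lambda$ be regular and uncountable, $2^\rho\le\varepsilon<\lambda$
and $\nu=2^\lambda$. Let $r$ be a $\nu$-gauge on $P\ne\emptyset$ with
$r(P)\ge\|a\|_{D(\rho,\nu)}$, and let $\chi\ge2^{|P|}+\lambda$. Then there are
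functions $z_\eta:[\chi]^{<\lambda}\to P$ ($\eta<\rho$) with the following
property.

Suppose that $U$ is a fine $\lambda$-complete $V$-ultrafilter on
$[\chi]^{<\lambda}$ in an $\varepsilon^+$-closed extension. Let
$W_\eta=\{Y\in{\cal P}(P)^V:z_\eta^{-1}[Y]\in U\}$, and for $K\subseteq\rho$
let
\[r^*(K)=\min\{r(Y):Y\in{\cal P}(P)^V\mbox{ and }Y\in W_\eta
\mbox{ for all }\eta\in K\}.\]
Then $r^*$ belongs to $V$ and is a $\rho$-gauge on $\rho$ there, and
$r^*(\rho)\ge a$.
\end{claim}

\Proof List ${\cal P}(P)$ as $\langle Y_\xi:\xi<\chi\rangle$. For
$s\in[\chi]^{<\lambda}$, the sets $Y_\xi$ ($\xi\in s$) divide $P$ into at most
$\nu$ atoms. By \ref{gauge}(3) we can choose points $z_\eta(s)$ ($\eta<\rho$)
such that the union of their atoms has $r$-value $\ge a$.

Let $U$ be given. Each $W_\eta$ is a $\lambda$-complete $V$-ultrafilter, and
$r^*\in V$ because $2^\rho\le\varepsilon$. Suppose that $Y_\xi$ lies in all the
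$W_\eta$. By completeness and fineness, there is $s$ with $\xi\in s$ and
$z_\eta(s)\in Y_\xi$ for all $\eta$. Then $Y_\xi$ contains the atoms of all
these points, so $r(Y_\xi)\ge a$. This proves $r^*(\rho)\ge a$.

Finally let $I,D,K,\langle K_\sigma:\sigma\in I\rangle\in V$ be as in the
definition of a $\rho$-gauge. Choose $Z_\sigma$ attaining the minimum in
$r^*(K_\sigma)$. The sequence of the $Z_\sigma$ is in $V$, and hence so is
\[Z=\bigcup_{\eta\in K}\ \bigcap\{Z_\sigma:\eta\in K_\sigma\}.\]
Since $|I|<\lambda$, we have $Z\in W_\eta$ for all $\eta\in K$. Each point of
$Z$ lies in $Z_\sigma$ for $D$-almost all $\sigma$. Therefore, computing ranks
in $V$,
\[r^*(K)\le r(Z)\le\|\sigma\mapsto r(Z_\sigma)\|_D
=\|\sigma\mapsto r^*(K_\sigma)\|_D.\]
\qed

\noindent{\bf Stage C: The forest.}

Let $\gamma=\|\alpha\|_{D(\kappa^+,\theta+\kappa^+)}$. By \ref{bound} we have
$\alpha\le\gamma<\mu^+$. Using $\otimes_\mu$, choose by induction on $i<\kappa$
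cardinals $\varepsilon_i<\lambda_i<\nu_i<\rho_i<\mu$ and forcing notions $Q_i$
such that:
\begin{description}
\item[(A)] $\varepsilon_i\ge\theta+\kappa+|\prod_{j<i}Q_j|$, and
$\varepsilon_i\ge2^{\rho_j}$ for $j<i$, and the $\varepsilon_i$ are cofinal in
$\mu$;
\item[(B)] $\lambda_i$ is $\varepsilon_i$-good and $\nu_i=2^{\lambda_i}$;
\item[(C)] $\rho_i$ is $\aleph_0$-good and $\rho_i>2^{\nu_i}$;
\item[(D)] $Q_i$ is $\varepsilon_i^+$-closed, has cardinality $<\mu$, and adds
a fine $\lambda_i$-complete $V$-ultrafilter $U_i$ on
$[2^{\rho_i}]^{<\lambda_i}$.
\end{description}

We define a forest $T$ consisting of two isomorphic trees, with roots $u_0$ and
$u_1$. Each node $u$ has a {\em birth stage} $\tau(u)<\kappa$, a {\em target}
$a(u)<\mu^+$ and an {\em expansion stage} $i(u)<\kappa$. The roots have birth
stage $0$ and target $\gamma$. Given $\tau(u)$ and $a(u)$, let $i=i(u)$ be the
least $i>\tau(u)$ with $\cf(a(u))\le\nu_i$, and put
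\[b(u)=\|a(u)\|_{D(\rho_{\tau(u)},\nu_i)}.\]
By \ref{bound}, $b(u)<\mu^+$. The filter here is on a set of cardinality
$\nu_i$, and the ranks of the functions into a fixed cofinal subset of $a(u)$
are cofinal in $b(u)$. So $b(u)$ has a cofinal subset of cardinality at most
$2^{\nu_i}<\rho_i$. Choose one, depending only on $\tau(u)$ and $a(u)$. For
each of its members give $u$ a child with that target and with birth stage
$i$. Thus
\begin{description}
\item[$(*)_2$] $b(u)=\sup\{a(w)+1:w\mbox{ is a child of }u\}$.
\end{description}
In particular, $u$ is a leaf exactly when $a(u)=0$.

The forest has no infinite branch. For if $\tau_n$ and $a_n$ were the birth
stages and targets along one, then
$a_{n+1}<\|a_n\|_{D(\rho_{\tau_n},\nu_{\tau_{n+1}})}$ for all $n$, contradicting
\ref{wf} and (C). Birth stages increase along branches, so counting finite
paths gives
\begin{description}
\item[$(*)_3$] at most $\rho_i$ nodes have birth stage $\le i$, and at most
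$\varepsilon_i$ nodes have birth stage $<i$.
\end{description}
Hence $|T|\le\mu$.

Let $T_u$ consist of $u$ and its descendants, and let $v^-$ be the parent of a
node $v$ which is not a root. Order the children of each node by their targets,
and put $u_0$ before $u_1$. Let $\prec$ be the resulting Kleene--Brouwer well
ordering of $T$. Thus $T_u$ is a $\prec$-interval, made of the subtrees of the
children of $u$ in their order, followed by $u$. Put
$\Lt(u)=\{w:w\prec u\}\setminus T_u$. This is an initial segment of $T$.

\medskip\noindent{\bf Stage D: Limits.}

Let $G$ be generic for the full product $\prod_{i<\kappa}Q_i$, and write
$V^i=V[G\restriction[i,\kappa)]$. These models decrease with $i$, and by (D),
\begin{description}
\item[$(*)_4$] every sequence in $V^i$ of at most $\varepsilon_i$ elements of
$V$ belongs to $V$.
\end{description}
All cardinal notation refers to $V$. The cardinal $\mu^+$ is regular in $V^0$.
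Otherwise it has there a cofinal subset of cardinality $\le\varepsilon_i$ for
some $i$. By (A) this set is covered by a subset of $\mu^+$ of cardinality
$\le\varepsilon_i$ in $V^i$, contradicting $(*)_4$.

For a leaf $u$ let $L_u=\{u\}$. For other nodes let
$L_u=\{u\}\cup(\{u\}\times\rho_{\tau(u)})$. We regard these sets as pairwise
disjoint. By recursion from the leaves we define $r_u$ and $\Phi_u$ so that:
\begin{description}
\item[(i)] in $V$, $r_u$ is a $\rho_{\tau(u)}$-gauge on $L_u$, and
$r_u(L_u)>a(u)$;
\item[(ii)] $\Phi_u$ maps each $f:T_u\to\theta$ from $V$ to a function
$\Phi_u(f):L_u\to\theta$ from $V$, and $\Phi_u(f)(u)=f(u)$;
\item[(iii)] for every $j<\kappa$, the family
$\langle r_u,\Phi_u:i(u)\ge j\rangle$ belongs to $V^j$.
\end{description}
For a leaf let $r_u(J)=|J|$ and $\Phi_u(f)=f$. Otherwise let $i=i(u)$ and, with
$w$ ranging over the children of $u$, put
\[P_u=\bigcup_wL_w,\qquad r^+_u(J)=\sup_wr_w(J\cap L_w),\qquad
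\Psi_u(f)=\bigcup_w\Phi_w(f\restriction T_w).\]
Here $|P_u|\le\rho_i\le\varepsilon_{i+1}$ and $i(w)\ge i+1$. So $r_u^+$ and each
$\Psi_u(f)$ belong to $V$, by $(*)_4$ for $V^{i+1}$. By \ref{gauge}(1) and
$(*)_2$, $r^+_u$ is a $\rho_i$-gauge with $r_u^+(P_u)\ge b(u)$.

Apply \ref{reduce} to $r_u^+$ and $a(u)$, with $\rho=\rho_{\tau(u)}$,
$\varepsilon=\varepsilon_i$, $\lambda=\lambda_i$, $\chi=2^{\rho_i}$ and
$U=U_i\in V^i$. We obtain $\lambda_i$-complete $V$-ultrafilters $W^u_\eta$ on
$P_u$, and a gauge $r^*_u$ with $r_u^*(\rho_{\tau(u)})\ge a(u)$. Define
\[r_u(J)=\begin{cases}r_u^*(\{\eta:(u,\eta)\in J\})+1&\mbox{if }u\in J,\\
0&\mbox{otherwise.}\end{cases}\]
Let $\Phi_u(f)(u)=f(u)$, and let $\Phi_u(f)(u,\eta)$ be the value which
$\Psi_u(f)$ takes on a set in $W^u_\eta$. This value exists as
$\theta<\lambda_i$.

Clause (i) follows from \ref{gauge}(2), and (ii) from $(*)_4$. We always take
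the first suitable sequence $\langle z_\eta\rangle$ in a well ordering fixed in
$V$. Then the recursion for the nodes with $i(u)\ge j$ uses only parameters
from $V$ and $\langle U_i:i\ge j\rangle$, which gives (iii).

\medskip\noindent{\bf Stage E: Embedding the forest.}

Fix $c:[\mu^+]^2\to\theta$ in $V$. By an {\em embedding} we mean an increasing
map $e\in V$ from an initial segment of $(T,\prec)$ into $\mu^+$. If $e$ is
defined at $w$ and $e(w)<y<\mu^+$, let
\[f_{w,y}(w')=c(e(w'),y)\qquad(w'\in T_w).\]
Suppose that $v$ is not a root, $e$ is defined on $\Lt(v)$, and $y<\mu^+$ is
above $e[\Lt(v)]$. The {\em type} $\tp_v(e,y)$ is the list of the following
data:
\begin{description}
\item[(a)] the colours $c(e(w),y)$, for $w\in\Lt(v)$ with
$\tau(w)\le\tau(v)$;
\item[(b)] the functions $\Phi_w(f_{w,y})$, for $w\in\Lt(v)$ with
$\tau(w)\le\tau(v)<i(w)$.
\end{description}
By $(*)_3$, a type is a function into $\theta$ from a set of cardinality
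$\le\rho_{\tau(v)}$ which depends only on $v$. By (iii), the map
$(e,y)\mapsto\tp_v(e,y)$ belongs to $V^{\tau(v)+1}$. So each type is in $V$.
An embedding $e$ defined at $v^-$ is {\em correct at $v$} if
\[\tp_v(e,e(v))=\tp_v(e,e(v^-)).\]

\begin{claim}\label{embed}
Let $u\in T$ and let $e$ be an embedding with domain $\Lt(u)$. For every large
enough $t<\mu^+$, there is an embedding $e'\supseteq e$ with domain
$\Lt(u)\cup T_u$ which sends $u$ to $t$ and is correct at every
$v\in T_u\setminus\{u\}$.
\end{claim}

\Proof We use induction from the leaves, for which the claim is clear. Let
$i=i(u)$ and let $\langle v_\xi:\xi<\xi^*\rangle$ list the children of $u$ in
order, so $|\xi^*|\le\rho_i$. Work in $V^{i+1}$. By (iii), types and correctness
at the descendants of $u$ are uniformly definable there.

For certain sequences $s$ of types, of length $\xi\le\xi^*$, we define an
embedding $e_s$ with domain $\Lt(u)\cup\bigcup_{\zeta<\xi}T_{v_\zeta}$. Let
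$e_\emptyset=e$. If $s$ has limit length and $e_{s'}$ is defined for all its
proper initial segments $s'$, let $e_s$ be their union. It is in $V$ by
$(*)_4$. Suppose that $e_s$ is defined and $s$ has length $\xi<\xi^*$. For each
possible type $q$ let
\[Z_{s,q}=\{y<\mu^+:y\mbox{ is above the range of }e_s\mbox{ and }
\tp_{v_\xi}(e_s,y)=q\}.\]
If $Z_{s,q}$ is unbounded, the induction hypothesis for $v_\xi$ gives an
extension $e_{s^\frown\langle q\rangle}$ of $e_s$ which sends $v_\xi$ into
$Z_{s,q}$ and is correct on $T_{v_\xi}\setminus\{v_\xi\}$. If $Z_{s,q}$ is
bounded, leave $e_{s^\frown\langle q\rangle}$ undefined.

All the sequences $s$ are in $V$, and there are at most $2^{\rho_i}<\mu$ pairs
$(s,q)$. Since $\mu^+$ is regular in $V^{i+1}$, some $t_0<\mu^+$ bounds the
ranges of all the $e_s$ and all the bounded sets $Z_{s,q}$. Given $t>t_0$,
define $s$ recursively by $s(\xi)=\tp_{v_\xi}(e_{s\restriction\xi},t)$. Then
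$t\in Z_{s\restriction\xi,s(\xi)}$, so this set is unbounded, and the recursion
continues up to $\xi^*$. The embedding $e_s\cup\{(u,t)\}$ is correct at each
$v_\xi$, since both relevant types equal $s(\xi)$. It is correct at their
descendants by construction. \qed

Applying the claim to $u_0$ and then to $u_1$, we get an embedding
$e:T\to\mu^+$ which is correct at every node other than the roots.

\medskip\noindent{\bf Stage F: Extracting the sets.}

Let $e$ be any such embedding. Call a node $w$ {\em settled} if
\[c(e(w),e(v))=c(e(w),e(v^-))\quad
\mbox{for every non-root $v$ with }w\in\Lt(v).\]
The set $S$ of settled nodes belongs to $V$, because $e$ and $c$ do.

\begin{claim}\label{long}
$\otp(S\cap T_{u_0},\prec)>\gamma$.
\end{claim}

\Proof For $u\in T$ let $E_u$ be the set of non-roots $v$ such that
$u\in\Lt(v)$ and $\tau(v)<i(u)$. Put
\[J_u=\{\ell\in L_u:\Phi_u(f_{u,e(v)})(\ell)=\Phi_u(f_{u,e(v^-)})(\ell)
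\mbox{ for all }v\in E_u\}.\]
By (iii) and $(*)_4$, $J_u\in V$. We prove by induction from the leaves that
\begin{description}
\item[$(*)_5$] $\otp(S\cap T_u)\ge r_u(J_u)$.
\end{description}
If $u\notin J_u$ the right side is $0$, so assume $u\in J_u$. Then $u$ is
settled. Indeed, the required equality follows from $u\in J_u$ when
$\tau(v)<i(u)$, and from correctness at $v$ and clause (a) when
$\tau(v)\ge i(u)$. This proves $(*)_5$ for leaves.

Suppose that $u$ is not a leaf, and let $i=i(u)$. For $v\in E_u$ let $Y_v$ be
the subset of $P_u$ on which $\Psi_u(f_{u,e(v)})$ and $\Psi_u(f_{u,e(v^-)})$
agree. By $(*)_3$ we have $|E_u|\le\varepsilon_i<\lambda_i$, and by $(*)_4$ the
sequence of the $Y_v$ is in $V$. Let $Y=P_u\cap\bigcap_{v\in E_u}Y_v$. If
$(u,\eta)\in J_u$, then every $Y_v$ belongs to $W^u_\eta$, and hence so does
$Y$. By the definitions of $r_u$ and $r_u^*$,
\[r_u(J_u)\le r_u^+(Y)+1.\]

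Next, $Y\cap L_w\subseteq J_w$ for every child $w$ of $u$. To see this, let
$v\in E_w$. There are two cases.
\begin{description}
\item[$(\alpha)$] $\tau(v)<i$. Then $v$ is not a descendant of $u$. Since
$w\in\Lt(v)$, it follows that $u\in\Lt(v)$, so $v\in E_u$. The equality required
in $J_w$ therefore holds on $Y\cap L_w$.
\item[$(\beta)$] $\tau(w)=i\le\tau(v)<i(w)$. Then the equality holds on all of
$L_w$, by correctness at $v$ and clause (b).
\end{description}
By monotonicity and the induction hypothesis,
\[r_u^+(Y)\le\sup_wr_w(J_w)\le\otp(S\cap T_u\setminus\{u\}).\]
As $u$ is settled and is the last point of $T_u$, we obtain $(*)_5$.

Every descendant of $u_1$ has birth stage at least $i(u_1)=i(u_0)$. So
$E_{u_0}=\emptyset$ and $J_{u_0}=L_{u_0}$. The claim now follows from $(*)_5$
and (i). \qed

We return to $V$ and prove 2). First we check that $X=e[S\cap T_{u_0}]$ is
simple. Fix $z\in T_{u_0}$ and let $A_z$ be the finite set consisting of $z$
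and its ancestors. Given $v\in T_{u_0}$ with $z\preceq v$, let $m$ be the first
term of the sequence $v,v^-,v^{--},\dots$ which lies in $A_z$. If $v'$ is an
earlier term, then $z\prec v'$ and $z\notin T_{v'}$, so every $w\prec z$ belongs
to $\Lt(v')$. Hence
\[c(e(w),e(v))=c(e(w),e(m))\quad\mbox{for all settled }w\prec z.\]
There are only finitely many possibilities for $m$, so $X$ is simple.

In particular, for each $x\in X$ the set $\{c(x,y):x<y\in X\}$ is finite.
Partition $X$ according to this set, into at most $\theta+\aleph_0$ pieces.
Apply \ref{gauge}(3) to the gauge $\otp$. By \ref{long} and the choice of
$\gamma$, some union of at most $\kappa$ pieces has order type $\ge\alpha$. This
union is simple, and $c$ takes at most $\kappa$ values on its pairs. This
proves 2).

For 3) let $\beta=\otp(T_{u_0},\prec)$. This ordinal is below $\mu^+$ and does
not depend on any colouring. Given $d$, put $c(x,y)=d(y,x)$ if $x<\beta\le y$,
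and $c(x,y)=0$ for all other pairs. Since $c$ is constant on $[\beta]^2$, the
order isomorphism from $T_{u_0}$ onto $\beta$ is correct at every descendant of
$u_0$. Extend it to all of $T$ by \ref{embed} for $u_1$, and use this extension
as $e$. Let $A=e[T_{u_1}]$ and $B=e[S\cap T_{u_0}]$. By \ref{long} both sets
have order type $>\gamma\ge\alpha$. For settled $w\in T_{u_0}$ and any
$v\in T_{u_1}$, passing from $v$ to $u_1$ through its ancestors gives
$d(e(v),e(w))=d(e(u_1),e(w))$. Initial segments of $A$ and $B$ of type $\alpha$
are as required, and Theorem \ref{main} is proved. \qed

\begin{theorem}\label{con}
Assume GCH.
\begin{enumerate}
\item If there are $\aleph_1$ supercompact cardinals, then some generic
extension satisfies GCH and
\[\aleph_{\omega_1+1}\to(\alpha)^2_k\qquad
\mbox{for all }\alpha<\aleph_{\omega_1+1}\mbox{ and }k<\omega.\]
\item If there is a proper class of supercompact cardinals, then in some class
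generic extension ZFC and GCH hold and every singular cardinal $\mu$ satisfies
$\otimes_\mu$. So the conclusions of Theorem \ref{main} hold there for every
singular $\mu$.
\end{enumerate}
\end{theorem}

\Proof We prove 2). The first $\omega_1$ steps of the same iteration give
$\otimes_{\aleph_{\omega_1}}$ and hence 1).

Let $\delta_0=\aleph_1$, and let $\delta_{\xi+1}$ be the least supercompact
cardinal above $\delta_\xi$. For limit $\xi$ let $\delta_\xi$ be the least
regular cardinal $\ge\sup_{\zeta<\xi}\delta_\zeta$. Let
$\langle P_\xi\rangle$ be the Easton support iteration which forces with
$\Levy(\delta_\xi,<\delta_{\xi+1})$ at step $\xi$. Let $H$ be generic, and let
$H_\xi$ be its restriction to $P_\xi$. We use the following standard facts (see
\cite{Cu} for the methods).
\begin{description}
\item[(a)] $V[H]$ satisfies ZFC and GCH, and its regular uncountable cardinals
are the $\delta_\xi$.
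\item[(b)] $P_\xi$ has a dense subset of cardinality $\le\delta_\xi$, and the
rest of the iteration is $\delta_\xi$-directed closed in $V[H_\xi]$.
\item[(c)] (Absorption.) If $\delta<\lambda<\lambda'$, where $\delta$ is regular
and $\lambda'$ is inaccessible, and $R$ is $\delta$-closed of cardinality
$<\lambda'$, then $\Levy(\delta,[\lambda,\lambda'))$ is equivalent to its
product with $R$.
\end{description}

Let $\mu$ be singular in $V[H]$. It is strong limit there, and it is a limit of
the $\delta_\xi$. Given an infinite $\delta<\mu$, choose $\xi$ with
$\delta<\delta_\xi<\mu$. We show that $\lambda=\delta_{\xi+1}$ is $\delta$-good
in $V[H]$.

Let $\lambda\le\nu<\mu$. Choose a successor ordinal $\zeta>\xi+1$ such that
$\chi=\delta_\zeta$ satisfies $(2^\nu)^{V[H]}<\chi<\mu$. By (b), the models
$V[H_\zeta]$ and $V[H]$ have the same set $[\nu]^{<\lambda}$, the same subsets
of it, and the same sequences of fewer than $\lambda$ such subsets. A
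$\delta_\xi$-closed forcing notion of $V[H_\zeta]$ remains $\delta_\xi$-closed
in $V[H]$. So it is enough to add the required ultrafilter over $V[H_\zeta]$
by a $\delta_\xi$-closed forcing of cardinality $<\mu$.

Write $V[H_\zeta]=V[H_{\xi+1}][h]$, where $h$ is generic for a
$\lambda$-directed closed forcing $R$ of cardinality $\le\chi$. We may assume
that the underlying set of $R$ is contained in $\chi$. In $V$, let $j:V\to M$
be the ultrapower by a normal fine ultrafilter on $[\chi]^{<\lambda}$. Then
$j(P_{\xi+1})=P_\xi*\Levy(\delta_\xi,<j(\lambda))$.

Apply (c) in $M[H_{\xi+1}]$, which contains $R$. Forcing over $V[H_\zeta]$ with
$\Levy(\delta_\xi,[\lambda,j(\lambda)))$ then gives a generic $H^*$ for
$j(P_{\xi+1})$ which extends $H_{\xi+1}$ and has $h\in M[H^*]$. So $j$ extends
to $j:V[H_{\xi+1}]\to M[H^*]$. Since $j\restriction\chi\in M$, the set $j[h]$
belongs to $M[H^*]$. It is directed and has cardinality $<j(\lambda)$ there, so
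it has a lower bound in $j(R)$. Force with $j(R)$ below this bound. This
forcing is $\delta_\xi$-closed in $V[H^*]$, because $M[H^*]$ is closed under
sequences of length $<\delta_\xi$ from $V[H^*]$. Now $j$ extends to
$V[H_\zeta]$, and
\[\{Y\in V[H_\zeta]:Y\subseteq[\nu]^{<\lambda}\mbox{ and }j[\nu]\in j(Y)\}\]
is a fine $\lambda$-complete $V[H_\zeta]$-ultrafilter. The two step forcing
which added it is $\delta_\xi$-closed. It has cardinality $<\mu$, since
$|j(\chi)|\le(2^\chi)^V<\mu$. Thus $\lambda$ is $\delta$-good, and
$\otimes_\mu$ holds in $V[H]$. \qed

\end{document}
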